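\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\I}{{\mathcal I}}
\newcommand{\LL}{{\mathcal L}}

\title{On interpolation inequalities under curvature and diameter bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the optimal constant in the logarithmic Sobolev inequality, and in the inequalities which interpolate between it and the Poincar\'e inequality, under a curvature-dimension condition and a bound on the diameter. It coincides with the optimal spectral gap. In particular, the bound $\pi^2/D^2$ of Payne--Weinberger and Zhong--Yang is a logarithmic Sobolev constant. The method also covers non-convex potentials and the fundamental gap $3\,\pi^2/D^2$. In non-negative curvature, $\pi^2/D^2$ remains optimal for an explicit range of exponents $p>2$. In large dimensions it is optimal up to Sobolev's critical exponent, while this fails in dimensions $3$ and $4$. We also prove an explicit, dimension-free stability estimate in the strong norm.
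\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction and main results}\label{Sec:Intro}

Let $\mu$ be a probability measure on a convex open subset of $\R^n$ or on a Riemannian manifold, and write $\|\cdot\|_p$ for the norm of $\mathrm L^p(\mu)$. Our subject is the family of \emph{interpolation inequalities}
\begin{equation}\label{Ineq:GNS}
\|\nabla u\|_2^2\ge\frac\lambda{p-2}\left(\|u\|_p^2-\|u\|_2^2\right)\quad\forall\,u\in\mathrm H^1(\mu)
\end{equation}
with $p\ge1$, $p\neq2$, together with its limit as $p\to2$, the \emph{logarithmic Sobolev inequality}
\begin{equation}\label{Ineq:LSI}
\|\nabla u\|_2^2\ge\frac\lambda2\int u^2\,\log\left(\frac{u^2}{\|u\|_2^2}\right)d\mu\quad\forall\,u\in\mathrm H^1(\mu)\,.
\end{equation}
No boundary condition is imposed. We write both inequalities as $\I[u]\ge\lambda\,\E_p[u]$, with $\I[u]:=\|\nabla u\|_2^2$, and denote by $\lambda_p(\mu)$ the largest admissible $\lambda$. The index is the exponent: $\lambda_1(\mu)$ is the spectral gap and $\lambda_2(\mu)$ is the logarithmic Sobolev constant. The test functions $u=1+\varepsilon f$ with $\varepsilon\to0$ show that
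\begin{equation}\label{Linearization}
\lambda_p(\mu)\le\lambda_1(\mu)\,.
\end{equation}
This inequality is strict in general. It is an equality on the sphere up to the critical exponent~\cite{BVV,Be93}, and for the Gaussian measure if $p\le2$~\cite{Gross,Be89}.

Brigati, Dolbeault and Simonov~\cite{BDS} obtain the second of these two cases from the first in the limit of large dimensions. For $d\mu=e^{-\phi}dx$ with $\mathrm{Hess}\,\phi\ge K>0$, they refine the Bakry--\'Emery bound $\lambda_p\ge K$ of~\cite{BE} into $\lambda_p\ge(2-p)\,\lambda_1+(p-1)\,K$, and they prove stability estimates in the $\mathrm H^1$ norm for $p<2$. Both improvements disappear at $p=2$. This raises the question of which sharp estimates of the spectral gap survive for $p\ge2$.

\medskip The classical estimates of this kind involve the diameter $D$. One has $\lambda_1\ge\pi^2/D^2$ on convex domains, by Payne and Weinberger~\cite{PW}, and on closed manifolds with non-negative Ricci curvature, by Zhong and Yang~\cite{ZY}. The optimal bound in terms of curvature, dimension and diameter is due to Kr\"oger, Chen and Wang, and Bakry and Qian~\cite{Kroger,CW,BQ}; see also~\cite{AC13,AN}. The corresponding isoperimetric problem was solved by E.~Milman~\cite{Milman}.

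For $\lambda_2$, estimates of the right order in $D$ can be found in~\cite{CY,Wang,Ledoux}. Cavalletti and Mondino~\cite{CM} showed that the optimal bounds for $\lambda_p$, $p\ge2$, are given by a minimization over one-dimensional densities, and identified the minimum when the diameter is that of the model sphere. Calderon~\cite{Calderon} estimated the minimum up to numerical factors for $p=2$ and infinite dimension. We are not aware of an earlier determination of its value, even for convex domains.

\medskip Let $(M,g)$ be a smooth $n$-dimensional Riemannian manifold in which any two points are joined by a minimizing geodesic. Closed connected manifolds and convex open subsets of $\R^n$ are examples. Let $d\mu=e^{-\phi}\,dv_g$ be a probability measure with $\phi$ smooth. Given $K\in\R$, $N\in[n,\infty]$ with $N>1$, and $D\in(0,\infty)$, we say that $\mu$ satisfies $\mathrm{CDD}(K,N,D)$ if
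\[
\mathrm{Ric}+\mathrm{Hess}\,\phi-\frac{d\phi\otimes d\phi}{N-n}\ge K\,g\quad\mbox{and}\quad\mathrm{diam}(M)\le D\,.
\]
As usual, $\phi$ has to be constant if $N=n$. If $K>0$ and $N<\infty$, we take $D\le\pi\sqrt{(N-1)/K}$, which is no restriction by Myers' theorem. Let $\Lambda_{K,N,D}$ be the spectral gap of the probability measure on $(-D/2,D/2)$ with density proportional to
\begin{equation}\label{Model}
\cos^{N-1}\Big(s\,\sqrt{K/(N-1)}\Big)\quad\mbox{if }N<\infty\,,\qquad e^{-K s^2/2}\quad\mbox{if }N=\infty\,.
\end{equation}
The cosine is a hyperbolic cosine if $K<0$.

\begin{theorem}\label{Thm:CDD}
If $\mu$ satisfies $\mathrm{CDD}(K,N,D)$, then
\[
\lambda_p(\mu)\ge\Lambda_{K,N,D}\quad\forall\,p\in[1,2]\,,
\]
with equality for the measure~\eqref{Model}. In particular, for $K=0$,
\[
\|\nabla u\|_2^2\ge\frac{\pi^2}{2\,D^2}\int u^2\,\log\left(\frac{u^2}{\|u\|_2^2}\right)d\mu\quad\forall\,u\in\mathrm H^1(\mu)\,.
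\]
\end{theorem}

\noindent By~\eqref{Linearization}, every family of examples which saturates the spectral gap estimate also saturates Theorem~\ref{Thm:CDD}. For $K=0$, thin boxes and thin flat tori do so in each dimension. For $K>0$ and maximal $D$, we recover the theorem of Bakry and \'Emery.

\medskip A pointwise bound on the curvature is in fact not needed. Let $\Omega\subset\R^n$ be a convex open set of diameter at most $D\in(0,\infty]$. Let $d\mu=e^{-\phi}dx$ be a probability measure on $\Omega$, with $\phi$ locally Lipschitz. Following~\cite{AC11}, up to terminology, we call a continuous function $\omega:[0,D/2)\to\R$ a \emph{modulus of convexity} of $\phi$ if
\begin{equation}\label{Modulus}
\big(\nabla\phi(y)-\nabla\phi(x)\big)\cdot\frac{y-x}{|y-x|}\ge2\,\omega\Big(\frac{|y-x|}2\Big)\quad\mbox{for a.e. }(x,y)\in\Omega^2\,.
\end{equation}
The function $\omega$ may take negative values. Set $W(s):=\int_0^{|s|}\omega$. We assume that $e^{-W}$ is integrable on $(-D/2,D/2)$ and denote by $\mu_\omega$ the probability measure on this interval with density proportional to $e^{-W}$.

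\begin{theorem}\label{Thm:Modulus}
Under Condition~\eqref{Modulus}, we have $\lambda_p(\mu)\ge\lambda_1(\mu_\omega)$ for all $n\ge1$ and $p\in[1,2]$.
\end{theorem}

\noindent For $p=1$, this is the bound given by reflection couplings or by moduli of continuity: see~\cite{CW,AC11,Eberle}. The point is that nothing is lost at $p=2$. A first consequence is a large class of measures with equality in~\eqref{Linearization}.

\begin{corollary}\label{Cor:Exact}
If $\omega$ is convex and $\omega(0)\le0$, then $\lambda_p(\mu_\omega)=\lambda_1(\mu_\omega)$ for all $p\in[1,2]$. In particular, Theorem~\ref{Thm:Modulus} is optimal for every such $\omega$.
\end{corollary}

\noindent This covers the potentials $|s|^r$ with $r\ge2$ and all double wells $s^4-a\,s^2$. A second consequence strengthens the fundamental gap theorem of Andrews and Clutterbuck~\cite{AC11}.

\begin{corollary}\label{Cor:Gap}
Let $\Omega\subset\R^n$ be a convex open set of diameter $D<\infty$ and $V$ a bounded convex function on $\Omega$. Let $E_0$ be the lowest Dirichlet eigenvalue of $-\Delta+V$ and $\varphi_0$ the normalized ground state. Then, for any $\varphi\in\mathrm H^1_0(\Omega)$ with $\int_\Omega\varphi^2\,dx=1$,
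\[
\int_\Omega\big(|\nabla\varphi|^2+V\,\varphi^2\big)\,dx-E_0\ge\frac{3\,\pi^2}{2\,D^2}\int_\Omega\varphi^2\,\log\left(\frac{\varphi^2}{\varphi_0^2}\right)dx\,.
\]
The constant is optimal.
\end{corollary}

\medskip When $N=\infty$, the exponent $p=2$ is critical: see Section~\ref{Sec:Counter}. When $N$ is finite, the case of the sphere suggests looking for optimal inequalities up to $2^*:=2\,N/(N-2)$. Let us define
\[
2^\flat:=\frac{6\,N-2}{3\,N-5}\,,
\]
so that $2^\flat=10$ if $N=2$, $2^\flat=4$ if $N=3$, and $2<2^\flat<2^*$ for all $N>2$.

\begin{theorem}\label{Thm:Sobolev}
Assume that $\mu$ satisfies $\mathrm{CDD}(K,N,D)$ with $2\le N<\infty$.
\begin{enumerate}
\item[(i)] If $2<p\le2^\flat$, then $\lambda_p(\mu)\ge\pi^2/D^2+K/2$.
\item[(ii)] If $K=0$ and $N\ge600$, then $\lambda_p(\mu)\ge\pi^2/D^2$ for all $p\in(2,2^*]$. In particular,
\begin{equation}\label{Ineq:Sobolev}
\|u\|_{2^*}^2\le\|u\|_2^2+\frac{4\,D^2}{(N-2)\,\pi^2}\,\|\nabla u\|_2^2\quad\forall\,u\in\mathrm H^1(\mu)\,.
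\end{equation}
\item[(iii)] If $N=3$ or $N=4$, Inequality~\eqref{Ineq:Sobolev} fails for the uniform measure on some convex subset of $\R^N$ of diameter $D$.
\end{enumerate}
\end{theorem}

\noindent For $K=0$, the constants in (i) and (ii) are optimal by~\eqref{Linearization}. Thus, in large dimensions, Sobolev's inequality on convex domains and on manifolds with non-negative Ricci curvature holds with the Payne--Weinberger constant. Non-sharp ranges of rigidity on convex domains were obtained by nonlinear flows in~\cite{DK}. The threshold $600$ comes from crude estimates. We do not know whether~\eqref{Ineq:Sobolev} holds for $5\le N<600$, nor what the optimal constant is for $p>2$ and $K\neq0$.

\medskip Our last result concerns stability. For the Gaussian measure on $\R^n$, the deficit in~\eqref{Ineq:LSI} controls an $\mathrm L^2$ distance to the optimal functions~\cite{DEFFL}, but not an $\mathrm H^1$ distance: see the review~\cite{BDSreview}. With a bounded diameter, the strong norm is controlled up to and including $p=2$.

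\begin{theorem}\label{Thm:Stability}
Assume that $\mu$ satisfies $\mathrm{CDD}(0,\infty,D)$, or that $\mu$ has a log-concave density on a convex open set of diameter at most $D$. For all $p\in(1,2]$ and $u\in\mathrm H^1(\mu)\setminus\{0\}$,
\[
\|\nabla u\|_2^2-\frac{\pi^2}{D^2}\,\E_p[u]\ge\frac{(p-1)^2}{10}\,\frac{\|\nabla u\|_2^4}{\|\nabla u\|_2^2+1000\,\frac{\pi^2}{D^2}\,\|u\|_2^2}\,.
\]
\end{theorem}

\noindent The exponent $4$ is optimal, as shown by $u=1+\varepsilon\cos(\pi s/D)$ on $(0,D)$. The same degeneracy occurs on the sphere~\cite{Frank} and, for $p<2$, for the Gaussian measure~\cite{BDS}.

\medskip Section~\ref{Sec:Needles} collects known tools, which reduce all of the above to ordinary differential equations. Section~\ref{Sec:TwoPoint} contains the proofs of Theorems~\ref{Thm:CDD} and~\ref{Thm:Modulus} and of their corollaries. They rest on a two-point maximum principle for the logarithm of an optimal function. Theorem~\ref{Thm:Sobolev} is proved in Section~\ref{Sec:Sobolev} by a change of unknown which leads to a Schr\"odinger equation. Theorem~\ref{Thm:Stability} is proved in Section~\ref{Sec:Stability}.

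%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{From arbitrary dimensions to ordinary differential equations}\label{Sec:Needles}

For $p\ge2$, $A>0$ and $B\ge0$, we shall work with the inequality
\begin{equation}\label{Defective}
\E_p[u]\le A\,\I[u]+B\,\|u\|_2^2\quad\forall\,u\in\mathrm H^1(\mu)\,.
\end{equation}
By Fatou's lemma, it is enough to prove it on a dense set of functions. It is also preserved by uniform limits of the potential and by increasing exhaustions of the domain. We call \emph{needle} a probability measure $e^{-\psi}ds$ on a compact interval, with $\psi$ smooth.

\subsection{Localization}

We use two published theorems.

\smallskip\noindent$\bullet$ \emph{Fradelizi and Gu\'edon}~\cite[Theorems~1 and~2]{FG}. Let $F$ and $G$ be continuous functions on a compact convex set $\mathcal K\subset\R^n$, and let $2\le N\le\infty$. Assume that $\int F\,d\sigma\ge0$ and $\int G\,d\sigma>0$ for some $(1/N)$-concave probability measure $\sigma$ on $\mathcal K$. Then either $F\ge0$ and $G>0$ at some point, or $\int F\,d\sigma'=0$ and $\int G\,d\sigma'>0$ for some probability measure $\sigma'$ on a segment of $\mathcal K$ with density proportional to
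\begin{equation}\label{Extremal}
e^{-a s}\quad\mbox{if }N=\infty\,,\qquad(a+b\,s)^{N-1}\quad\mbox{if }N<\infty\,.
\end{equation}
Here $0$-concave means log-concave. On an interval, a density $e^{-\psi}$ with $\psi''\ge\psi'^2/(N-1)$ defines a $(1/N)$-concave measure.

\smallskip\noindent$\bullet$ \emph{Klartag}~\cite[Theorem~1.2]{Klartag}. Let $\mu$ satisfy $\mathrm{CDD}(K,N,D)$ with $n\ge2$, and let $F$ be integrable with $\int F\,d\mu=0$. Then $\mu=\int\mu_\alpha\,d\nu(\alpha)$, where, for almost every $\alpha$, we have $\int F\,d\mu_\alpha=0$ and $\mu_\alpha$ is either a point mass or a measure carried by a minimizing geodesic. In the latter case, its density with respect to arclength is $e^{-\psi}$ on an open interval, with $\psi$ smooth and
\begin{equation}\label{CD1}
\psi''\ge K+\frac{\psi'^2}{N-1}\,.
\end{equation}

\begin{lemma}\label{Lem:Localization}
Fix $p\ge2$, $A>0$ and $B\ge0$.
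\begin{enumerate}
\item[(a)] Inequality~\eqref{Defective} holds for every $\mu$ satisfying~\eqref{Modulus} if it holds for all needles of length less than $D$ whose potential has modulus $\omega$.
\item[(b)] It holds for every $\mu$ satisfying $\mathrm{CDD}(K,N,D)$ if it holds for all needles of length less than $D$ which satisfy~\eqref{CD1}.
\item[(c)] If $K=0$ and $N\ge2$, it holds for the needles in {\rm(b)} if it holds for the densities~\eqref{Extremal} on all intervals of length less than $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define
\[
(F,G_0):=\begin{cases}\big(1-u^2,\ \tfrac12\,u^2\log u^2\big)&\mbox{if }p=2\,,\\[2pt]\big(|u|^p-1,\ \tfrac{1-u^2}{p-2}\big)&\mbox{if }p>2\,,\end{cases}
\qquad G:=G_0-A\,|\nabla u|^2-B\,u^2\,.
\]
By homogeneity, \eqref{Defective} says that $\int F\,d\mu=0$ implies $\int G\,d\mu\le0$. We have $G\le0$ at every point where $F\ge0$, so point masses never provide counterexamples. Moreover, the derivative of $u$ along a geodesic is bounded by $|\nabla u|$.

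(a) On compact subsets of $\Omega$, Condition~\eqref{Modulus} is preserved by mollification, after which it holds for all $x\neq y$. We may therefore replace $\Omega$ by a convex body $\mathcal K\subset\Omega$ and take $u$ and $\phi$ smooth. Suppose that $\int F\,d\mu=0<\int G\,d\mu$. Apply~\cite{FG} with $N=\infty$ to $F\,e^{-\phi}$, $G\,e^{-\phi}$ and the uniform measure on $\mathcal K$. We obtain a counterexample to~\eqref{Defective} on a segment, with potential $\phi+a\,s$ up to a constant. This potential has modulus $\omega$, a contradiction.

(b) For $n=1$ we only need an exhaustion. For $n\ge2$, take $u$ smooth and bounded with $\int F\,d\mu=0$, and apply~\cite{Klartag}. By assumption and by exhaustion, $\int G\,d\mu_\alpha\le0$ for almost every $\alpha$. We conclude by integrating in $\alpha$.

(c) Apply~\cite{FG} to $F$ and $G$, with $\sigma$ equal to the given needle.
\end{proof}

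\subsection{Optimal functions on needles}

Let $\LL:=\Delta-\nabla\phi\cdot\nabla$, with $\phi=\psi$ on a needle. The Euler--Lagrange equation is
\begin{equation}\label{EL}
-\LL u=\lambda\,u\,g_p(u)\,,\qquad g_p(u):=\frac{u^{p-2}-1}{p-2}\ \mbox{ if }p>2\,,\qquad g_2(u):=\log u\,,
\end{equation}
with homogeneous Neumann boundary conditions. The next lemma goes back to Rothaus~\cite{Rothaus}.

\begin{lemma}\label{Lem:Existence}
Let $\mu$ be a needle, $p\ge2$ and $\lambda>0$. The supremum
\[
\beta:=\sup\big\{\lambda\,\E_p[v]-\I[v]\,:\,\|v\|_p=1\big\}
\]
is attained by a smooth positive function $v$, and a positive multiple $u$ of $v$ solves~\eqref{EL}. In particular, if~\eqref{EL} has no non-constant positive solution, then $\lambda_p(\mu)\ge\lambda$.
\end{lemma}

\begin{proof}
Under the constraint, $\E_p[v]\le1/(p-2)$ if $p>2$, and $\E_2[v]\le\log\|v\|_\infty\le C+\log\big(1+\sqrt{\I[v]}\big)$. Maximizing sequences are therefore bounded in $\mathrm H^1$ and have uniformly convergent subsequences. This gives a maximizer $v\ge0$. It is of class $C^2$, satisfies the Neumann conditions, and solves
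\[
-\LL v=\lambda\,v\log v-\beta\,v\quad\mbox{if }p=2\,,\qquad-\LL v+\tfrac\lambda{p-2}\,v=\sigma\,v^{p-1}\quad\mbox{with }\sigma>0\mbox{ if }p>2\,.
\]
If $v$ vanished at some point, $v'$ would vanish there too. Osgood's uniqueness criterion, which applies to $v\log|v|$, would then give $v\equiv0$. Hence $v$ is positive and smooth, and multiplication by a constant leads to~\eqref{EL}. Finally, $\beta=0$ if $v$ is constant.
\end{proof}

\subsection{From $p=2$ to $p<2$}

The following is Beckner's argument~\cite{Be89}, written with a defect.

\begin{lemma}\label{Lem:Beckner}
Let $\mu$ be as in Theorem~\ref{Thm:CDD} or~\ref{Thm:Modulus}, with $\lambda_2(\mu)\ge\Lambda>0$. Assume that~\eqref{Defective} holds with $p=2$ and $A=(1-\theta)/\Lambda$ for some $\theta\in[0,1)$. Then, for any $p\in[1,2]$,
\[
\E_p[u]\le\frac{1-(p-1)\,\theta}\Lambda\,\I[u]+2\,B\,\|u\|_2^2\,.
\]
In particular, the choice $\theta=B=0$ gives $\lambda_p(\mu)\ge\lambda_2(\mu)$.
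\end{lemma}

\begin{proof}
By continuity we may take $1<p<2$. Let $P_t$ be the Markov semigroup of the Dirichlet form $\I/\Lambda$, and define $t$ by $e^{-2t}=(p-1)^{1-\theta}$. Gross' theorem~\cite[Theorem~5.2.3]{BGL} gives $\|P_tu\|_2\le e^{B(2-p)/p}\,\|u\|_p$, so that
\[
\|u\|_p^2\ge\|P_tu\|_2^2-2\,B\,(2-p)\,\|u\|_2^2\,.
\]
By~\eqref{Linearization}, the spectrum of the form lies in $\{0\}\cup[1,\infty)$. Hence $\|u\|_2^2-\|P_tu\|_2^2\le(1-e^{-2t})\,\I[u]/\Lambda$. It remains to use $(p-1)^{-\theta}\ge1+\theta\,(2-p)$, which gives $1-e^{-2t}\le(2-p)\big(1-(p-1)\,\theta\big)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A two-point maximum principle for the logarithmic Sobolev inequality}\label{Sec:TwoPoint}

If $u>0$ solves~\eqref{EL} with $p=2$, then $h=\log u$ solves
\begin{equation}\label{HJ}
\LL h+|\nabla h|^2+\lambda\,h=0\,.
\end{equation}
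This differs from the eigenvalue equation only by the term $|\nabla h|^2$. One-point maximum principles were applied to~\eqref{HJ} in~\cite{CY,Wang}, where this term has to be estimated. We use instead the two-point method developed for eigenfunctions in~\cite{AC11,AN,Ni}. At a pair of contact points the two gradients coincide, and the nonlinear term cancels. This cancellation is familiar for viscous Hamilton--Jacobi equations~\cite{IL,Conforti}. A related idea, the contraction of a Lipschitz norm of the logarithm of an optimal function, is used for Markov chains in~\cite{CMS}.

\subsection{A rigidity result}

We start by constructing a barrier.

\begin{lemma}\label{Lem:Barrier}
Let $0<\lambda'<\lambda_1(\mu_\omega)$ and $0<R<D/2$. There is a function $f\in C^2([0,R])$ such that
\[
f''-\omega\,f'+\lambda'f=0\,,\quad f>0\quad\mbox{and}\quad f'>0\quad\mbox{on }[0,R]\,.
\]
\end{lemma}

\begin{proof}
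Let $f_\eta$ solve the equation with $f_\eta(R)=1$ and $f_\eta'(R)=\eta$. Suppose that $f_0(s_0)=0$ for some $s_0\in[0,R)$. Let $g$ be the odd function equal to $0$ on $[0,s_0]$, to $f_0$ on $[s_0,R]$, and to $1$ on $[R,D/2)$. It has zero mean, and an integration by parts gives
\[
\int|g'|^2\,d\mu_\omega=\lambda'\int_{|s|<R}g^2\,d\mu_\omega\le\lambda'\int g^2\,d\mu_\omega\,.
\]
This contradicts $\lambda'<\lambda_1(\mu_\omega)$. Hence $f_0>0$ on $[0,R]$, and $f:=f_\eta$ is positive for $\eta>0$ small enough. The function $e^{-W}f'$ is then decreasing and positive at $R$, so $f'>0$.
\end{proof}

Only the case $n=1$ of the next result is needed, but the proof is the same in all dimensions.

\begin{proposition}\label{Prop:Rigidity}
Let $\Omega\subset\R^n$ be a bounded, strictly convex domain of class $C^1$ with diameter less than $D$. Let $\phi\in C^1(\overline\Omega)$ satisfy~\eqref{Modulus}, and let $0<\lambda<\lambda_1(\mu_\omega)$. Then any solution $h\in C^2(\Omega)\cap C^1(\overline\Omega)$ of~\eqref{HJ} with $\partial_\nu h=0$ on $\partial\Omega$ is constant.
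\end{proposition}

\begin{proof}
Take $f$ from Lemma~\ref{Lem:Barrier}, with $\lambda<\lambda'<\lambda_1(\mu_\omega)$ and $2R=\mathrm{diam}(\Omega)$. If $h$ is not constant, then
\[
m:=\max_{x,\,y\in\overline\Omega}\,\frac{h(y)-h(x)}{2\,f\big(|y-x|/2\big)}
\]
is positive and is attained at a pair with $x\neq y$. At this pair, the function
\[
Z(x,y):=h(y)-h(x)-2\,m\,f\big(|y-x|/2\big)
\]
reaches its maximum, which is $0$. Let $s=|y-x|/2$ and $e=(y-x)/|y-x|$.

If $y\in\partial\Omega$, then $e\cdot\nu(y)>0$ by strict convexity. Thus $\nabla_yZ\cdot\nu(y)=-\,m\,f'(s)\,e\cdot\nu(y)<0$, which is impossible at a maximum. The same argument applies to $x$. Both points are therefore interior, and
\begin{equation}\label{Contact}
\nabla h(x)=\nabla h(y)=m\,f'(s)\,e\,.
\end{equation}
The second variation of $Z$ along $(x-t\,e,\,y+t\,e)$ gives $\partial_e^2h(y)-\partial_e^2h(x)\le2\,m\,f''(s)$. Along $(x+t\,v,\,y+t\,v)$ with $v\perp e$, it gives $\partial_v^2h(y)-\partial_v^2h(x)\le0$. Summing over an orthonormal basis and using~\eqref{Modulus} and~\eqref{Contact}, we find
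\[
\LL h(y)-\LL h(x)\le2\,m\,\big(f''(s)-\omega(s)\,f'(s)\big)=-\,2\,m\,\lambda'f(s)\,.
\]
On the other hand, \eqref{HJ} and~\eqref{Contact} give
\[
\LL h(y)-\LL h(x)=-\,\lambda\,\big(h(y)-h(x)\big)=-\,2\,m\,\lambda\,f(s)\,.
\]
Hence $\lambda\ge\lambda'$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Modulus}]
By Proposition~\ref{Prop:Rigidity} and Lemma~\ref{Lem:Existence}, every needle of length less than $D$ with modulus $\omega$ satisfies $\lambda_2\ge\lambda_1(\mu_\omega)$. Lemma~\ref{Lem:Localization}~(a) extends this bound to $\mu$, and Lemma~\ref{Lem:Beckner} extends it to $p\in[1,2)$.
\end{proof}

\subsection{The curvature-dimension-diameter condition}

\begin{proof}[Proof of Theorem~\ref{Thm:CDD}]
Let $\omega$ solve $\omega'=K+\omega^2/(N-1)$ with $\omega(0)=0$. Then $e^{-W}$ is the function~\eqref{Model}, so that $\lambda_1(\mu_\omega)=\Lambda_{K,N,D}$.

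Consider a needle of length less than $D$ which satisfies~\eqref{CD1}. Fix an interior point $c$ and set $z(s):=\frac12\big(\psi'(c+s)-\psi'(c-s)\big)$. Then $z(0)=0$ and
\[
z'\ge K+\frac{\psi'(c+s)^2+\psi'(c-s)^2}{2\,(N-1)}\ge K+\frac{z^2}{N-1}\,.
\]
By comparison, $z\ge\omega$, which means that $\psi$ has modulus $\omega$. The lower bound now follows from Theorem~\ref{Thm:Modulus} with $n=1$, Lemma~\ref{Lem:Localization}~(b) and Lemma~\ref{Lem:Beckner}. The measure~\eqref{Model} itself satisfies $\mathrm{CDD}(K,N,D)$, so~\eqref{Linearization} gives equality in that case. Finally, $\Lambda_{0,N,D}=\pi^2/D^2$.
\end{proof}

\begin{remark}
According to~\cite{CM}, the logarithmic Sobolev constant of an essentially non-branching $\mathrm{CD}(K,N)$ metric measure space, with $1<N<\infty$ and diameter at most $D$, is bounded from below by the infimum of the constants of the one-dimensional $\mathrm{CD}(K,N)$ densities on intervals of length at most $D$. Since~\eqref{CD1} is preserved by mollification of $\psi$, this infimum equals $\Lambda_{K,N,D}$. Theorem~\ref{Thm:CDD} with $p=2$ therefore holds on such spaces as well.
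\end{remark}

\subsection{Exact constants and the fundamental gap}

\begin{proof}[Proof of Corollary~\ref{Cor:Exact}]
By Theorem~\ref{Thm:Modulus} and~\eqref{Linearization}, we only have to check that $W$ has modulus $\omega$. If $x<0<y$, convexity gives
\[
W'(y)-W'(x)=\omega(y)+\omega(-x)\ge2\,\omega\big(\tfrac{y-x}2\big)\,.
\]
If $0<x<y$, convexity and $\omega(0)\le0$ give
\[
\omega(y)-\omega(x)\ge\omega(y-x)-\omega(0)\ge\omega(y-x)+\omega(0)\ge2\,\omega\big(\tfrac{y-x}2\big)\,.
\]
The case $x<y<0$ follows by symmetry.
\end{proof}

\begin{remark}
Let $\phi$ be the sum of a potential with Hessian at least $\mathrm{Id}$ and of an $L$-Lipschitz function. Then~\eqref{Modulus} holds with $\omega(s)=s-L$, so $\lambda_2(\mu)$ is at least the spectral gap of the measure proportional to $e^{-s^2/2+L\,|s|}\,ds$. The product of this measure with a Gaussian shows that the bound is optimal in every dimension. This gives the best constant, for strongly log-concave measures, in the perturbation theorem of Aida and Shigekawa~\cite{AS}. By Muckenhoupt's criterion it is of order $L\,e^{-L^2/2}$ for large $L$. See~\cite{BP} for explicit bounds based on transport maps.
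\end{remark}

\begin{proof}[Proof of Corollary~\ref{Cor:Gap}]
Assume first that $\Omega$ is smooth and uniformly convex and that $V$ is smooth. By~\cite[Theorem~1.5]{AC11},
\[
\big(\nabla\log\varphi_0(y)-\nabla\log\varphi_0(x)\big)\cdot\frac{y-x}{|y-x|}\le-\,\frac{2\,\pi}D\,\tan\Big(\frac{\pi\,|y-x|}{2\,D}\Big)\,.
\]
Thus $d\mu=\varphi_0^2\,dx$ satisfies~\eqref{Modulus} with $\omega(s)=\frac{2\pi}D\tan(\pi s/D)$. The density of $\mu_\omega$ is proportional to $\cos^2(\pi s/D)$. This is the law of the latitude on a three-dimensional sphere of diameter $D$, so $\lambda_1(\mu_\omega)=3\,\pi^2/D^2$. For $\varphi\in C_c^\infty(\Omega)$ and $u=\varphi/\varphi_0$, we have
\[
\int_\Omega\big(|\nabla\varphi|^2+(V-E_0)\,\varphi^2\big)\,dx=\int_\Omega|\nabla u|^2\,d\mu\,,
\]
and Theorem~\ref{Thm:Modulus} gives the inequality.

In general, exhaust $\Omega$ by smooth uniformly convex domains and mollify $V$. By the variational characterization and Rellich's theorem, the lowest eigenvalues converge to $E_0$ and the ground states converge to $\varphi_0$ in $\mathrm L^2$. Fatou's lemma applies to the non-negative integrand $\varphi^2\log(\varphi^2/\varphi_0^2)-\varphi^2+\varphi_0^2$. It allows us to pass to the limit, first in the domain and then from $C_c^\infty$ to $\mathrm H_0^1$.

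Linearizing around $\varphi_0$ gives back the bound $3\,\pi^2/D^2$ on the gap, which is sharp for thin boxes. This proves optimality.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Gagliardo--Nirenberg--Sobolev inequalities in finite dimension}\label{Sec:Sobolev}

For $p>2$, the zero order term in the equation for $\log u$ is no longer linear, and the argument of Section~\ref{Sec:TwoPoint} breaks down. In dimension one, it can be replaced by a change of unknown.

\subsection{A Schr\"odinger equation and the range $p\le2^\flat$}

\begin{lemma}\label{Lem:Schrodinger}
Let $p\ge2$ and let $u>0$ solve~\eqref{EL} on a needle. Set
\[
y:=\frac{u'}u\,,\qquad L:=\frac{4-p}3\,\log u-\frac\psi2\,,\qquad Y:=y\,e^L\,.
\]
Then $Y$ vanishes at both endpoints and $-\,Y''+Q\,Y=\lambda\,Y$, where
\begin{equation}\label{Q}
Q=\frac{\psi''}2-\frac{3\,(p-2)}{4\,(p+2)}\,\psi'^2+\frac{p-1}{p+2}\Big(\psi'-\frac{p+2}3\,y\Big)^2\,.
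\end{equation}
\end{lemma}

\begin{proof}
Equation~\eqref{EL} reads $y'+y^2-\psi'y=-\,\lambda\,g$ with $g=g_p(u)$, and $g'=\big(1+(p-2)\,g\big)\,y$. Differentiating and eliminating $g$, we get
\[
y''+\big((4-p)\,y-\psi'\big)\,y'=\big(\psi''-\lambda+(p-2)\,(y^2-\psi'y)\big)\,y\,.
\]
Since $L'=\frac{4-p}3\,y-\frac12\,\psi'$, we also have
\[
e^{-L}\,Y''=y''+\big((4-p)\,y-\psi'\big)\,y'+\big(L'^2-\tfrac12\,\psi''\big)\,y\,.
\]
The equation therefore holds with
\[
Q=\frac{\psi''}2+L'^2+(p-2)\,(y^2-\psi'y)=\frac{\psi''}2+\frac{\psi'^2}4-\frac23\,(p-1)\,\psi'y+\frac{(p-1)\,(p+2)}9\,y^2\,.
\]
Completing the square gives~\eqref{Q}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Sobolev}~(i)]
The condition $p\le2^\flat$ is equivalent to $\frac{3\,(p-2)}{4\,(p+2)}\le\frac1{2\,(N-1)}$. On a needle which satisfies~\eqref{CD1}, it follows that $Q\ge K/2$. If $u$ is not constant, then $Y\not\equiv0$. Multiplying the equation by $Y$ and using Wirtinger's inequality, we obtain $\lambda\ge\pi^2/D^2+K/2$. We conclude with Lemma~\ref{Lem:Existence} and Lemma~\ref{Lem:Localization}~(b).
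\end{proof}

\subsection{The critical exponent in large dimensions}

\begin{proof}[Proof of Theorem~\ref{Thm:Sobolev}~(ii)]
Any $p\in(2,2^*]$ is the critical exponent of some real $N'\ge N$, and $\mathrm{CDD}(0,N,D)$ implies $\mathrm{CDD}(0,N',D)$. It is therefore enough to treat $p=2^*$ for all real $N\ge600$. Set $k:=N-1\ge599$, so that $p=2\,(k+1)/(k-1)$.

By Lemma~\ref{Lem:Localization} and by scaling, we have to prove that $\lambda_p\ge1$ for the densities~\eqref{Extremal} on intervals of length $\pi$. For a constant density, $Q\ge0$ and we argue as in (i). There remains the density proportional to $r^k$ on $[r_0,r_1]$, with $r_0\ge0$ and $r_1=r_0+\pi$. We distinguish two cases.

\medskip\noindent\textit{\textbf{Case 1:} $r_0+r_1\le k/\pi$.} We use the sharp Sobolev inequality in positive curvature, which states that an interval satisfying~\eqref{CD1} with $K>0$ and $N>2$ has $\lambda_{2^*}\ge K\,N/(N-1)$: see~\cite[Theorem~6.8.3]{BGL} and~\cite{CM}.

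In the variable $\vartheta$ defined by $r=r_1\sin\vartheta$, the density is proportional to $e^{-\chi}=\sin^k\vartheta\,\cos\vartheta$, and
\[
\chi''-\frac{\chi'^2}k=k+3+\Big(1-\frac1k\Big)\tan^2\vartheta\ge k\,.
\]
Inequality~\eqref{Ineq:GNS} thus holds in this variable with $\lambda=k$. Since $|dr/d\vartheta|^2=r_1^2-r^2\le\pi\,(r_0+r_1)\le k$, it holds in the variable $r$ with $\lambda=1$.

\medskip\noindent\textit{\textbf{Case 2:} $r_0+r_1>k/\pi$.} Now $r_0>\frac k{2\pi}-\frac\pi2$. With $c(r):=k/r=-\,\psi'(r)$ and $k\ge599$, this implies
\begin{equation}\label{Numbers}
\max c\le6.4\quad\mbox{and}\quad\frac{\max c}{\min c}=1+\frac\pi{r_0}\le1.034\,.
\end{equation}
By Lemma~\ref{Lem:Existence}, it suffices to rule out a non-constant positive solution of~\eqref{EL} with $\lambda=1$. Assume that there is one and define $\tau$ by
\[
1+\tau=-\,\frac{p+2}3\,\frac yc\,.
\]
We have $\psi''=c^2/k$ and
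\[
\frac{p-1}{p+2}=\frac{k+3}{4\,k}\,,\qquad\frac{p-2}{p+2}=\frac1k\,,\qquad\frac{4-p}{p+2}=\frac{k-3}{2\,k}\,.
\]
Hence~\eqref{Q} becomes
\[
Q=\frac{c^2}4\Big(\frac{k+3}k\,\tau^2-\frac1k\Big)\ge\frac{c^2}4\Big(\tau^2-\frac1k\Big)\,.
\]
In the rest of the proof, integrals and norms are taken with respect to $dr$, and $Y$ is multiplied by a constant so that $\|Y\|_2=1$. Then $\|Y'\|_2^2+\int Q\,Y^2=1$, while $\|Y'\|_2\ge1$ by Wirtinger's inequality. It follows that $\int c^2\,\tau^2\,Y^2\le\frac1k\int c^2\,Y^2$. Using~\eqref{Numbers}, we get
\begin{equation}\label{Small}
\varepsilon:=\|\tau\,Y\|_2\le\frac{1.034}{\sqrt k}\le0.043\quad\mbox{and}\quad\|Y'\|_2\le\Big(1+\frac{6.4^2}{4\,k}\Big)^{1/2}\le1.01\,.
\end{equation}

We claim that $\varepsilon$ cannot be this small. The function $1+\tau$ is a constant multiple of $r\,e^{-L}\,Y$, and
\[
\frac1r-L'=\frac ck-\frac c2+\frac{k-3}{2\,k}\,c\,(1+\tau)=\frac c{2\,k}\big((k-3)\,\tau-1\big)\,.
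\]
Therefore
\[
Y\,\tau'=(1+\tau)\,Y'+\frac c{2\,k}\big((k-3)\,\tau-1\big)\,(1+\tau)\,Y\,.
\]
The function $Z:=(1-2\,\tau)\,Y^2$ vanishes at both endpoints and satisfies
\[
Z'=-\,6\,\tau\,Y\,Y'-\frac ck\big((k-3)\,\tau-1\big)\,(1+\tau)\,Y^2\,.
\]
By the Cauchy--Schwarz inequality, \eqref{Numbers} and~\eqref{Small},
\[
\int|Z'|\le6\,\varepsilon\,\|Y'\|_2+6.4\,\Big(\varepsilon+\frac1k\Big)\,(1+\varepsilon)\le0.261+0.301<0.57\,.
\]
On the other hand,
\[
\int|Z'|\ge2\,\max Z\ge\frac2\pi\int Z\ge\frac2\pi\,(1-2\,\varepsilon)>0.58\,.
\]
This contradiction completes the proof.
\end{proof}

\subsection{Counterexamples}\label{Sec:Counter}

\begin{proof}[Proof of Theorem~\ref{Thm:Sobolev}~(iii)]
Let $\Omega$ be the intersection of the ball $\{|x|<D\}\subset\R^N$ with an open circular cone of vertex $0$ and total aperture at most $\pi/3$. It is convex and has diameter $D$. On radial functions, the uniform probability measures of $\Omega$ and of the ball give the same integrals.

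Test~\eqref{Ineq:GNS} with $p=2^*$ on truncated Aubin--Talenti functions which concentrate at the origin. The $\mathrm L^2$ term is negligible, and the Euclidean Sobolev constant is $\frac14\,N\,(N-2)\,|\mathbb S^N|^{2/N}$. With $\mathbb B^N$ the unit ball of $\R^N$, we obtain
\[
\lambda_{2^*}(\mu)\,D^2\le N\left(\frac{|\mathbb S^N|}{|\mathbb B^N|}\right)^{2/N}.
\]
The right-hand side is $3\,(3\pi/2)^{2/3}<8.5$ if $N=3$ and $16/\sqrt3<9.3$ if $N=4$. Both values are less than $\pi^2$.
\end{proof}

\begin{remark}
Under $\mathrm{CDD}(0,\infty,D)$ there is no positive lower bound on $\lambda_p$ for any $p>2$. Take $\mu$ proportional to $e^{-as}ds$ on $(0,1)$ and $u=(s-\frac12)_+$. As $a\to+\infty$, we have $\|u'\|_2^2+\|u\|_2^2=O(e^{-a/2})$, whereas $\|u\|_p^2$ is of order $a^{-2}\,e^{-a/p}$.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Stability results in the strong norm}\label{Sec:Stability}

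Theorem~\ref{Thm:Stability} comes from a quantitative form of rigidity. When $\lambda$ is slightly above the threshold, the logarithm of any solution of~\eqref{EL} on an exponential needle has a small Lipschitz constant.

\begin{lemma}\label{Lem:Lipschitz}
Let $a\in\R$ and $\lambda>1$. If $h''-a\,h'+h'^2+\lambda\,h=0$ on $[0,\pi]$ and $h'(0)=h'(\pi)=0$, then
\[
\max|h'|^2\le64\,\pi^2\,\lambda^2\,(\lambda-1)\,.
\]
\end{lemma}

\begin{proof}
Integrals are taken with respect to the Lebesgue measure. Let $y=h'$ and $m=\max|y|$, and let $\bar h$ be the mean value of $h$. With the monic polynomial $P(t):=t^2-a\,t+\lambda\,\bar h$, the equation reads
\[
P(y)=-\,y'-\lambda\,(h-\bar h)\,.
\]
Since $y$ vanishes at both endpoints, $\int P(y)\,y'=0$, that is, $\int y'^2=\lambda\int y^2$. Squaring the equation and using $\int(h-\bar h)^2\le\int y^2$, we get
\[
\int P(y)^2=\int y'^2-2\,\lambda\int y^2+\lambda^2\int(h-\bar h)^2\le\lambda\,(\lambda-1)\int y^2\,.
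\]

On $[-1,1]$, the function $\mathrm{sign}(|t|-\frac12)$ is orthogonal to affine functions, and its integral against $t^2$ equals $\frac12$. By scaling, $\int_J|P|\ge m^3/16$ on any interval $J$ of length $m$. As $y$ goes from $0$ to $\pm\,m$ and back, we have $\int|P(y)|\,|y'|\ge m^3/8$. The Cauchy--Schwarz inequality now gives
\[
\frac{m^6}{64}\le\int P(y)^2\int y'^2\le\lambda^2\,(\lambda-1)\Big(\int y^2\Big)^2\le\pi^2\,\lambda^2\,(\lambda-1)\,m^4\,.\qedhere
\]
\end{proof}

\begin{lemma}\label{Lem:Defect}
Let $\mu$ be as in Theorem~\ref{Thm:Stability} with $D=\pi$. For any $\theta\in(0,1/5]$,
\[
\E_2[u]\le(1-\theta)\,\I[u]+1250\,\theta^2\,\|u\|_2^2\quad\forall\,u\in\mathrm H^1(\mu)\,.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{Lem:Localization}, we may assume that $\mu$ is proportional to $e^{-as}ds$ on an interval of length at most $\pi$. Dilating the interval decreases $\I$ and leaves the other terms unchanged, so we may take the length equal to $\pi$.

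Let $\lambda=1/(1-\theta)$, and let $\beta$, $v$ and $u$ be as in Lemma~\ref{Lem:Existence} with $p=2$. Lemma~\ref{Lem:Lipschitz} applies to $h=\log u$, and $\I[v]=\int h'^2\,v^2\,d\mu\le\max|h'|^2$. Since $\E_2[v]\le\I[v]$ by Theorem~\ref{Thm:Modulus},
\[
\frac\beta\lambda\le\frac{\lambda-1}\lambda\,\I[v]\le64\,\pi^2\,\lambda\,(\lambda-1)^2=\frac{64\,\pi^2\,\theta^2}{(1-\theta)^3}\le125\,\pi^2\,\theta^2\le1250\,\theta^2\,.
\]
The conclusion follows from the definition of $\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Stability}]
By scaling and homogeneity, assume that $D=\pi$ and $\|u\|_2=1$, and let $\mathsf i=\I[u]$. There is nothing to prove if $\mathsf i=0$. Otherwise, Lemmas~\ref{Lem:Defect} and~\ref{Lem:Beckner} give
\[
\mathsf i-\E_p[u]\ge\theta\,\big((p-1)\,\mathsf i-2500\,\theta\big)\quad\forall\,\theta\in(0,1/5]\,.
\]
Choose $\theta=\dfrac{(p-1)\,\mathsf i}{5\,(\mathsf i+1000)}$. Then $2500\,\theta\le\frac12\,(p-1)\,\mathsf i$, and therefore
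\[
\mathsf i-\E_p[u]\ge\frac{(p-1)^2}{10}\,\frac{\mathsf i^2}{\mathsf i+1000}\,.\qedhere
\]
\end{proof}

\begin{remark}
Theorem~\ref{Thm:Stability} implies a statement of Obata type. Let $\mu$ be the uniform measure on a closed connected manifold with non-negative Ricci curvature and diameter $D$, and assume that $\lambda_2(\mu)=\pi^2/D^2$. By~\cite{Rothaus}, either $\lambda_2(\mu)=\lambda_1(\mu)$ or~\eqref{Ineq:LSI} has a non-constant optimal function. Theorem~\ref{Thm:Stability} excludes the second alternative. Hence $\lambda_1(\mu)=\pi^2/D^2$, and the manifold is a circle by the theorem of Hang and Wang~\cite{HW}.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
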